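\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Non-uniqueness for the cubic Dirac equation]{\bf Non-uniqueness for the cubic Dirac equation below the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s<(d-1)/2$ and a dense set of data in $H^s$, the cubic Dirac equation in $d=2$ and $d=3$ space dimensions has a continuum of solutions in $C^0([0,T],H^s)$. This is the entire range below the scaling exponent, and for $d=3$ it contains the energy space. The solutions are bounded at positive times, and each of them is a strong limit of smooth solutions. They branch off a self-similar solution, whose instability at large angular momentum is derived from a Zakharov-Shabat eigenvalue problem.
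\end{abstract}
\maketitle
\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\hspace{-1.5em}{\it 2020 Mathematics Subject Classification:} 35Q41, 35A02, 35C06}

\section{Introduction and main results}
We study the cubic Dirac equation
\begin{equation}\label{eq}
i(\partial_t+\alpha\cdot\nabla)\psi+M\beta\psi=-\langle\beta\psi,\psi\rangle\beta\psi
\end{equation}
in $d=2$ or $d=3$ space dimensions, subject to
\begin{equation}\label{data}
\psi(0)=\psi_0\in H^s(\R^d)\,.
\end{equation}
The spinor $\psi$ has values in $\C^2$ if $d=2$ and in $\C^4$ if $d=3$, and $M$ is real. The hermitian matrices $\alpha^1,\dots,\alpha^d,\beta$ anticommute pairwise and have square $I$. The scalar product is linear in its first argument.

Equation (\ref{eq}) is Soler's model \cite{So} of a self-interacting spinor field. Its smooth solutions conserve the charge $\|\psi\|_{L^2}^2$ and the energy
$$\int\Big(\langle(-i\alpha\cdot\nabla-M\beta)\psi,\psi\rangle-\tfrac12\langle\beta\psi,\psi\rangle^2\Big)dx\,.$$
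The Sobolev exponent singled out by scaling is $s_d=\frac{d-1}{2}$.

For $d=3$ Escobedo and Vega \cite{EV} obtained local well-posedness when $s>1$. For $d=2$ Pecher \cite{P} obtained it when $s>1/2$, together with uniqueness in all of $C^0([0,T],H^s)$ when $s>3/4$. Small data in the critical space give global solutions, as shown by Bejenaru and Herr \cite{BH1}, \cite{BH2} for $M\neq0$ and by Bournaveas and Candy \cite{BC} for $M=0$. Candy and Herr \cite{CH} gave a unified proof, and classes of large global solutions were constructed by Candy, Herr and Nakanishi \cite{CHN}.

These results leave open the range $s<s_d$, which contains the charge class and, for $d=3$, the energy space. Scaling suggests that the dependence on the data deteriorates there, but it does not decide whether the data still determine the solution. The ill-posedness results for Dirac equations with a power nonlinearity that we know of concern equations without gauge invariance \cite{DO} or one space dimension \cite{ST}. Non-uniqueness of weak solutions is known for some other dispersive equations, see \cite{Sh}, \cite{Ch}, \cite{QZ}.

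We prove that uniqueness fails for (\ref{eq}) for every $s<s_d$ and every mass. It cannot be restored by requiring the conservation laws, nor by admitting only strong limits of smooth solutions. For this last notion of solution the exponent $s_d$ is therefore the exact threshold.

The plan of deriving non-uniqueness from an unstable self-similar solution is due to Jia and \v{S}ver\'ak \cite{JS}. Obtaining such a solution from an unstable steady state by means of a large parameter is the idea of Vishik \cite{V} and of Albritton, Bru\'e and Colombo \cite{ABC}, who treat equations with an external force. No force is present here. Our main task is to show that a radial standing wave of (\ref{eq}) is unstable. Such a wave consists of an incoming and an outgoing beam, and these feed pairs of waves travelling in opposite directions along lines which miss the centre. In optics this mechanism is known as mirrorless oscillation in four-wave mixing \cite{YP}. At large angular momentum it leads to the system of Zakharov and Shabat \cite{ZS}, and an eigenvalue is found by a variant of their trace formulas. We pass to the nonlinear equation with approximate solutions of high order, in the manner of Grenier \cite{G}, and with conormal estimates of the kind used by M\'etivier \cite{Me}.

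We work with the polar form of the Dirac operator (cf. \cite{Th}, Section 4.6). Put $r=|x|$, $\alpha_r=\alpha\cdot x/r$, $\Omega_{ij}=x_i\partial_j-x_j\partial_i$ and $K=s_d-\sum_{i<j}\alpha^i\alpha^j\Omega_{ij}$. Then
\begin{equation}\label{polar}
\alpha\cdot\nabla=\alpha_r\Big(\partial_r+\frac{s_d-K}{r}\Big)\,.
\end{equation}
The operator $K$ is symmetric on the sphere, commutes with $\beta$ and anticommutes with $\alpha_r$. It equals $s_d$ on constants. It preserves the spherical harmonics of degree $\ell$, and squaring (\ref{polar}) shows that on these
\begin{equation}\label{K}
(K-\ell-s_d)(K+\ell+s_d-1)=0\,.
\end{equation}
In particular $K$ is invertible. Let $E=\ker(\beta-I)$. Every spinor field has unique $E$-valued components $\psi_\pm$ with
$$\psi=r^{-s_d}\Big(\frac{I+\alpha_r}{2}\psi_++\frac{I-\alpha_r}{2}\psi_-\Big)\,.$$
In the null coordinates $a=t+r$, $b=t-r$ equation (\ref{eq}) becomes
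\begin{equation}\label{null}
\begin{aligned}
2\partial_a\psi_+&=\big(K/r+iM+ir^{1-d}\re\langle\psi_+,\psi_-\rangle\big)\psi_-\,,\\
2\partial_b\psi_-&=\big(-K/r+iM+ir^{1-d}\re\langle\psi_+,\psi_-\rangle\big)\psi_+\,.
\end{aligned}
\end{equation}
Hence a locally bounded function which solves the equation on both sides of the light cone $b=0$ is a weak solution, provided $\psi_-$ has no jump. The same holds for the linearized equations below.

We abbreviate
$$\cD=\partial_t+\alpha\cdot\nabla\,,\quad F_0(\psi)=i\langle\beta\psi,\psi\rangle\beta\psi\,,\quad F(\psi)=F_0(\psi)+iM\beta\psi\,,$$
so that (\ref{eq}) is $\cD\psi=F(\psi)$. We also set $z=b/a$, $\rho=(t^2+r^2)^{1/2}$ and $\delta=\frac{d-2}{2}$. The letter $Z$ stands for any of the vector fields $t\partial_t+x\cdot\nabla$, $\Omega_{ij}$, $t\partial_j+x_j\partial_t$. By $|Z^{\le k}f|$ we mean the sum of the moduli of all derivatives of $f$ of order at most $k$ along these fields. They are tangent to the cone, and
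\begin{equation}\label{KS}
|t-r|\,|\nabla_{t,x}f|\lesssim|Z^{\le1}f|\,.
\end{equation}
For $|z|\le1/2$ the fields $Z$ and the fields $a\partial_a$, $b\partial_b$, $\Omega_{ij}$ are combinations of each other, with smooth coefficients which are homogeneous of degree $0$.

Two facts about ordinary differential equations will be needed. The first is the Liouville-Green approximation.
\begin{prop}\label{LG}
Let $k>0$ be smooth on $(y_0,\infty)$, let $\varphi$ be a real primitive of $k$, and suppose that ${\mathcal V}(y)=\int_y^\infty k^{-1/2}|(k^{-1/2})''|$ is finite. Then $U''+k^2U=0$ has a solution $U=k^{-1/2}e^{i\varphi}(1+\epsilon)$ with $|\epsilon|,\,|\epsilon'|/k\le e^{\mathcal V}-1$.
\end{prop}
\begin{proof}
\cite{O}, Chapter 6, Theorem 2.2.
\end{proof}
The second is the persistence of exponential dichotomies (cf. \cite{Co}).
\begin{prop}\label{dich}
Let $A=\operatorname{diag}(A_1,A_2)$ be a constant matrix on $\C^l\times\C^l$ with $A_1+A_1^*\le-2c_0$ and $A_2+A_2^*\ge2c_0>0$. Let $|B(y)|\le c_0/4$ and let $G$ be bounded on $[R,\infty)$. Then $Y'=(A+B)Y+G$ has exactly one bounded solution $Y=(Y_1,Y_2)$ with prescribed $Y_1(R)$. It depends holomorphically on parameters if $A,B,G$ do.

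If $G=0$, it tends to zero and $Y_2(R)={\mathcal M}Y_1(R)$ with $|{\mathcal M}|\le2$. The matrix ${\mathcal M}$ is continuous under convergence of $A$ and weak-$*$ convergence of $B$.
\end{prop}
\begin{proof}
The bounded solutions are the fixed points of
$$Y_1=e^{(y-R)A_1}Y_1(R)+\int_R^ye^{(y-y')A_1}(BY+G)_1\,dy'\,,\quad Y_2=-\int_y^\infty e^{(y-y')A_2}(BY+G)_2\,dy'.$$
This map contracts the supremum norm by the factor $1/2$. For $G=0$ it also gives $\limsup|Y|\le\frac12\limsup|Y|$. The last statement follows from the Arzel\`a-Ascoli theorem and uniqueness.
\end{proof}

We can now state our results. Solutions are understood in the sense of distributions.
\begin{theorem}\label{T1}
Let $d\in\{2,3\}$. There are $A\in\C$, $\omega>0$ and a unit vector $e\in E$ with the following property. Let $M\in\R$, and let $\psi_0$ be compactly supported, smooth outside the origin, and such that
\begin{equation}\label{datum}
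\psi_0(x)=A\,|x|^{-\frac12+i\omega}(I-\alpha_r)e\qquad\mbox{near }x=0\,.
\end{equation}
Then for some $T>0$ the problem (\ref{eq}), (\ref{data}) has solutions
$$\psi^\zeta\in\bigcap_{s<s_d}C^0([0,T],H^s(\R^d))\,,\qquad\zeta\in[-1,1]\,,$$
no two of which coincide on any interval $[0,T']$, $T'>0$. They have compact support, are of class $C^1$ off the cone $|x|=t$, and satisfy $|\psi^\zeta|\lesssim(t+|x|)^{-1/2}$.
\end{theorem}
Thus $\psi^\zeta\in L^p_tL^\infty_x$ for all $p<2$, while Gronwall's inequality gives uniqueness in $C^0_tL^2_x\cap L^2_tL^\infty_x$. Our second theorem shows that smooth approximation does not single out one of these solutions.
\begin{theorem}\label{T2}
For every $\zeta$ there is a sequence of smooth, compactly supported solutions of (\ref{eq}) on $[0,T]$ which converges to $\psi^\zeta$ in $C^0([0,T],H^s(\R^d))$ for all $s<s_d$.
\end{theorem}
\begin{Cor}\label{C1}
Let $s<s_d$. Every $\psi_0$ in a dense subset of $H^s(\R^d)$ is the datum of a continuum of local solutions in $C^0_tH^s_x$ which conserve the charge and, if $d=3$, the energy. For no $T'>0$ does the solution map for smooth data have an extension, with values in the distributions on $(0,T')\times\R^d$, that is continuous in the $H^s$ topology at such a $\psi_0$.
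\end{Cor}

The basic theory of semilinear symmetric hyperbolic systems (see \cite{R}) is used freely. This comprises local existence for smooth data, uniqueness and finite propagation speed for bounded solutions, and propagation of $H^s$ bounds, $s\ge0$, as long as the solution stays bounded. Throughout, $\chi_0\in C_0^\infty(-2,2)$ equals $1$ on $[-1,1]$.

\section{Proof of the Theorems}
\begin{proof}[{\bf Proof of Theorem \ref{T1}}]
The solutions are constructed near the origin in Proposition \ref{P} below. Choose $r_0<\rho_0/6$ such that (\ref{datum}) holds for $r\le5r_0$. Solve (\ref{eq}) on an interval $[0,3T]$, $3T\le r_0$, with a smooth datum which equals $\psi_0$ for $r\ge r_0$. By finite propagation speed this solution agrees with $\psi^\zeta$ for $2r_0<r<4r_0$, and we use it to continue $\psi^\zeta$ to $r\ge3r_0$.

Dominated convergence gives $\psi^\zeta\in C^0([0,3T],L^2)$. By interpolation it remains to bound $\psi^\zeta(t)$ in $H^s$, uniformly in $t$, for $0\le s<s_d$. For $d=2$ we split $\psi^\zeta(t)$ into pieces supported where $|t-r|\sim2^{-j}$. By (\ref{KS}) the $j$-th piece is $O(2^{-j/2})$ in $L^2$ and $O(2^{j/2})$ in $H^1$ for large $j$, so the sum converges in $H^s$. For $d=3$ property (iii) bounds $\psi^\zeta(t)$ in $W^{1,p}$ for all $p<2$, and Sobolev's embedding gives the claim.
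\end{proof}

\begin{prop}\label{P}
There are $A,\omega,e$ such that for every $M$ and some $\rho_0>0$ equation (\ref{eq}) has solutions $\psi^\zeta$, $\zeta\in[-1,1]$, in $\{t>0,\ \rho<\rho_0\}$, with the initial value (\ref{datum}) and the following properties.
\begin{itemize}
\item[(i)] $|Z^{\le8}\psi^\zeta|\lesssim\rho^{-1/2}$.
\item[(ii)] No two of them coincide in a neighbourhood of the origin.
\item[(iii)] If $d=3$, then $\psi^\zeta$ is continuous across the cone and $|\nabla\psi^\zeta|\lesssim\rho^{-1}|t-r|^{-1/2}$.
\end{itemize}
\end{prop}

Its proof rests on three lemmas, for which we need some preparation. Let $\cP$ be the space of spinor fields $\Phi$ on $\{t\ge0\}\setminus\{0\}$ such that
\begin{itemize}
\item $\Phi$ is homogeneous of degree $0$ and smooth off the cone,
\item $|Z^{\le k}\Phi|$ is bounded for every $k$,
\item for fixed $t$ and $r$, $\Phi$ is a polynomial in $x/r$, of degree bounded independently of $t,r$.
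\end{itemize}
For real $\gamma$ let $\cA_\gamma$ consist of the finite sums of functions
$$\rho^{\gamma+i\nu}(\log\rho)^l\,\Phi\,,\qquad\nu\in\R\,,\quad l\in{\mathbb N}_0\,,\quad\Phi\in\cP\,.$$
The sum $\cA_{\ge\gamma}=\sum_{\gamma'\ge\gamma}\cA_{\gamma'}$ is direct, and the orders $\gamma$ add up in the trilinear expressions which arise from $F_0$.

We look for a self-similar solution $\Psi$ of the massless equation. Let $\varepsilon=1/\omega$, and define $y$ and $\sigma$ by
$$|z|=e^{-2\varepsilon y}\,,\qquad\sigma=\frac{1-z}{2\varepsilon}\,.$$
Then $r=\varepsilon a\sigma$ and $\sigma'=z$, where the prime denotes $d/dy$. On either side of the cone $y$ runs through $[0,\infty)$, and $y=\infty$ is the cone. Inside ($z>0$) the value $y=0$ is the axis $r=0$. Outside ($z<0$) it is the plane $t=0$. The ansatz
\begin{equation}\label{ansatz}
(\Psi_+,\Psi_-)=\varepsilon^\delta a^{\delta+i\omega}\,(P(y)e,\,Q(y)e)
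\end{equation}
reduces (\ref{null}) with $M=0$ to
\begin{equation}\label{prof}
P'=-2(i+\varepsilon\delta)P+\Big(\frac{s_d}{\sigma}+iV\Big)Q\,,\qquad Q'=z\Big(\frac{s_d}{\sigma}-iV\Big)P\,,
\end{equation}
where $V=\sigma^{1-d}\re(P\bar Q)$. Let $\cL=\cD-F_0'(\Psi)$ be the real-linear linearization. Write the components of $w$ as $\varepsilon^\delta a^{\delta+i\omega}(p,q)$, with $E$-valued functions $p,q$ of $\theta=\omega\log a$, $y$ and $x/r$. Then $\cL w=0$ means
\begin{equation}\label{lin}
\begin{aligned}
p'+2\partial_\theta p&=-2(i+\varepsilon\delta)p+(K/\sigma+iV)q+iV_1Qe\,,\\
q'&=z\big((K/\sigma-iV)p-iV_1Pe\big)\,,
\end{aligned}
\end{equation}
with $V_1=\sigma^{1-d}\re(\langle p,Qe\rangle+\langle q,Pe\rangle)$. Inside the cone (\ref{prof}) and (\ref{lin}) also make sense for $\varepsilon=0$, with $z=1$ and $\sigma=y$. They then describe a standing wave and its linearization.

We call a solution of such a system inside the cone {\it regular} if it is bounded as $y\to0$. The associated spinor field is then $O(r^{-s_d})=o(r^{1-d})$, so it solves its equation weakly across the axis. In the variable $x/t$ homogeneous solutions satisfy a system with principal part $(\alpha-x/t)\cdot\nabla$, which is elliptic for $|x|<t$. Consequently a self-similar solution which is bounded near the axis is smooth there. So are the regular solutions of the linear problems below.

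\begin{lemma}\label{L1}
There are $\omega>0$, a unit vector $e\in E$ and a solution $\Psi\in\rho^{-\frac12+i\omega}\cP$ of $\cD\Psi=F_0(\Psi)$ of the form (\ref{ansatz}) with the following properties.
\begin{itemize}
\item[(a)] $\Psi(0,x)=A|x|^{-\frac12+i\omega}(I-\alpha_r)e$ for some $A\in\C$.
\item[(b)] On both sides of the cone $Q=Q_\infty+O(|z|)$, where $(2\varepsilon)^{d-1}|Q_\infty|^2\le1$.
\item[(c)] For some $\gamma\ge1/2$ there is $W\in\cA_\gamma$, $W\neq0$, which vanishes for $r>t$ and solves $\cL W=0$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Part I: The profile equation.} Inside the cone put $P\pm Q=2y^{s_d}u_\pm$. Then (\ref{prof}) takes the form $u_+'=G_+$, $(y^{d-1}u_-)'=y^{d-1}G_-$. Here $G_\pm$ are smooth functions of $(y,\varepsilon,u_+,u_-)$, also at $y=0$ and $\varepsilon=0$. Picard iteration gives a unique local solution with $u_+(0)=u_*$ and $u_-(0)=0$, which depends continuously on $(u_*,\varepsilon)$.

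For $\varepsilon=0$ and $0\le u_*\le1$ this solution is $(P,Q)=y^{s_d}e^{-iy}(u+iv,u-iv)$, where $u,v$ are real and
\begin{equation}\label{flat}
u'=(1+V)v\,,\qquad v'=-(1-V)u-\frac{d-1}{y}v\,,\qquad V=u^2-v^2\,.
\end{equation}
With $n=u^2+v^2$ and $H=n-V^2/2$ we find
\begin{equation}\label{H}
H'=-\frac{2(d-1)}{y}(1+V)v^2\,.
\end{equation}
If $n\le1$, then $n/2\le H\le n$ and $H'\le0$. For $u_*<1$ we have $H(0)<1/2$, so the solution is global and $n<1$. The values $u_*=0$ and $u_*=1$ give constant solutions with $H=0$ and $H=1/2$.

Next we prove a bound which is uniform in $\varepsilon$ and valid on both sides of the cone. Let $L=|P(y_1)|^2+|Q(y_1)|^2$ and $\eta=\sigma^{-1}+L\sigma^{1-d}$. We claim that if $\eta(y_1)$ is smaller than an absolute constant, the solution exists on $[y_1,\infty)$ and satisfies there
\begin{equation}\label{apriori}
|P|^2\le|P(y_1)|^2+C\eta(y_1)L\,,\qquad\big||Q|^2-|Q(y_1)|^2\big|\le C\eta(y_1)L\,.
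\end{equation}
Write $P\bar Q=R_1+iR_2$, $\Gamma=s_dR_1/\sigma+VR_2$ and $B=VR_1/2-s_dR_2/\sigma$. From (\ref{prof}) we compute
$$(|P|^2)'=-4\varepsilon\delta|P|^2+2\Gamma\,,\qquad(|Q|^2)'=2z\Gamma\,,$$
$$B'=2\Gamma-\frac{s_dz}{\sigma}\Big(VR_1-\frac{R_2}{\sigma}\Big)-2\varepsilon\delta\Big(VR_1-\frac{s_dR_2}{\sigma}\Big)\,.$$
As long as $|P|^2+|Q|^2\le2L$ we have $|B|\lesssim\eta L$. Since $\varepsilon\le1/\sigma$, it follows that
\begin{align*}
\big|(|P|^2-B)'+4\varepsilon\delta(|P|^2-B)\big|&\lesssim\eta L\,(|z|/\sigma+\varepsilon\delta)\,,\\
\big|(|Q|^2-zB)'\big|&\lesssim\eta L\,|z|/\sigma\,.
\end{align*}
Inside the cone $\sigma$ increases, and outside it decreases from $1/\varepsilon$ to $1/(2\varepsilon)$. As $\sigma'=z$, both $\sup_{y\ge y_1}\eta$ and $\int_{y_1}^\infty\eta|z|\sigma^{-1}dy$ are $O(\eta(y_1))$. Integration and a continuity argument give (\ref{apriori}).

\smallskip\noindent
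{\bf Part II: Separation of the angular variables.} Reductions of this type are familiar from the stability theory of solitary waves, cf. \cite{BCK}. Replacing $(x_2,\alpha^2)$ by $(-x_2,-\alpha^2)$ if necessary, we choose $e\in E$ with $|e|=1$ and $\alpha^1\alpha^2e=ie$. For a large integer $\ell$ put
$$Y=\big((x_1+ix_2)/r\big)^\ell\,,\qquad\kappa=\ell+s_d\,,\qquad\kappa_1=\kappa_3=\kappa\,,\qquad\kappa_2=1-\kappa\,.$$
Since $\alpha\cdot\nabla(r^\ell Ye)=0$, we have $K(Ye)=\kappa_1Ye$. By (\ref{K}) we can write $\bar Ye=Y_2+Y_3$ with $KY_j=\kappa_jY_j$. If $d=2$, then $Y_3=0$. If $d=3$, then $\langle\alpha^j\alpha^3e,e\rangle=0$ for $j=1,2$, because $\alpha^j\alpha^3$ anticommutes with $\alpha^1\alpha^2$. In both cases $\langle K(\bar Ye),e\rangle=(s_d-\ell)\bar Y$, which gives
$$\langle Y_j,e\rangle=c_j\bar Y\,,\qquad c_3=\frac{d-2}{2\kappa-1}\,,\qquad c_2=1-c_3\,.$$
From now on $j$ runs from $1$ to $d$. We put $c_1=1$, $\iota_1=1$ and $(P_1,Q_1)=(P,Q)$. For $j\ge2$ we put $\iota_j=-1$ and $(P_j,Q_j)=(\bar P,\bar Q)$. Let
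\begin{equation}\label{mode}
p=e^{\Lambda\theta}p_1(y)\,Ye+\sum_{j\ge2}\overline{e^{\Lambda\theta}p_j(y)}\;Y_j\,,
\end{equation}
and likewise for $q$. The $d$ angular functions here are linearly independent. Then (\ref{lin}) holds if
\begin{equation}\label{sys}
\begin{aligned}
p_j'&=-2(i\iota_j+\varepsilon\delta+\Lambda)p_j+(\kappa_j/\sigma+i\iota_jV)q_j+i\iota_jfQ_j\,,\\
q_j'&=z\big((\kappa_j/\sigma-i\iota_jV)p_j-i\iota_jfP_j\big)\,,
\end{aligned}
\end{equation}
where $f=\frac12\sigma^{1-d}\sum_jc_j(p_j\bar Q_j+q_j\bar P_j)$. We call $\Lambda$ an {\it eigenvalue} if $\re\Lambda>0$ and (\ref{sys}) has a nontrivial regular solution for which all $e^{\Lambda y}(p_j,q_j)$ are bounded.

Near $y=0$ the system reads $y(p_j,q_j)'=\kappa_j(q_j,p_j)$, up to a coefficient matrix of size $O(y)$. We apply Proposition \ref{dich} in the variable $-\log y$. It shows that the regular solutions vanish at $y=0$ and form a space of dimension $d$. For $\Lambda$ in a bounded set this space has a basis which is holomorphic in $\Lambda$ and continuous in $\varepsilon$.

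\smallskip\noindent
{\bf Part III: A Zakharov-Shabat system.} For $\tau\in\R$ let
$$\Theta(\tau)=\frac{\tau}{\tau-i}\,,\qquad g(\tau)=\frac c2\,(1+\tau^2)^{-s_d}\,\Theta(\tau)\,.$$
A dot denotes $d/d\tau$. All derivatives of $g$ belong to $L^2$. We fix $c$ so large that
\begin{equation}\label{neg}
\|g\|_{L^4}^4>\|\dot g\|_{L^2}^2\,.
\end{equation}
Let $\Sigma$ be the set of $\mu$ with $\re\mu>0$ for which
\begin{equation}\label{ZS}
\dot C_1=\mu C_1-i\bar gC_2\,,\qquad\dot C_2=-\mu C_2-igC_1
\end{equation}
has a nontrivial bounded solution on $\R$. We show that $\Sigma$ is discrete and not empty.

Since $g\in L^2$, Young's inequality allows us to solve
$$\tilde C_1=1-i\int_{-\infty}^\tau\bar g\tilde C_2\,d\tau'\,,\qquad\tilde C_2=-i\int_{-\infty}^\tau e^{-2\mu(\tau-\tau')}g\tilde C_1\,d\tau'$$
by iteration near $-\infty$. This gives a solution $C^-=e^{\mu\tau}\tilde C$ of (\ref{ZS}) which is holomorphic in $\mu$. The derivative of $|\tilde C|^2$ is $-4\re\mu\,|\tilde C_2|^2$. Hence $|\tilde C|\le1$, $\tilde C_2\in L^2$, and $\tilde C\to({\mathfrak a}(\mu),0)$ as $\tau\to\infty$, where ${\mathfrak a}$ is holomorphic and $|{\mathfrak a}|\le1$. In the same way there is a solution $C^+$ with $e^{\mu\tau}C^+\to(0,1)$ as $\tau\to\infty$, and $\det(C^-,C^+)={\mathfrak a}(\mu)$. It follows that $\Sigma$ is the zero set of ${\mathfrak a}$.

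Let $\mu$ be real and large. The quotient $\varrho=i\tilde C_2/\tilde C_1$ satisfies $\dot\varrho=-2\mu\varrho+g+\bar g\varrho^2$ and $\varrho(-\infty)=0$. Thus $|\varrho|\le\|g\|_{L^\infty}/\mu$ on $\R$, and ${\mathfrak a}=\exp(-\int\bar g\varrho\,d\tau)$. The function
$$\frac{g}{2\mu}-\frac{\dot g}{4\mu^2}+\frac{\ddot g+|g|^2g}{8\mu^3}$$
solves the same equation up to an error $O(\mu^{-3})$ in $L^2$, so it differs from $\varrho$ by $O(\mu^{-4})$ in $L^2$. Therefore
\begin{equation}\label{trace}
-\mu\log|{\mathfrak a}(\mu)|=\frac12\|g\|_{L^2}^2+\frac{\|g\|_{L^4}^4-\|\dot g\|_{L^2}^2}{8\mu^2}+O(\mu^{-3})\,.
\end{equation}
In particular ${\mathfrak a}$ does not vanish identically. If it had no zero, $-\log|{\mathfrak a}|$ would be a nonnegative harmonic function in the right half-plane. By the Poisson representation $-\mu\log|{\mathfrak a}(\mu)|$ would then be nondecreasing for $\mu>0$. This contradicts (\ref{trace}) and (\ref{neg}).

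\smallskip\noindent
{\bf Part IV: An eigenvalue for $\varepsilon=0$.} Put $N=\sqrt{\kappa(\kappa-1)}$, $\xi=y/N$ and $\Lambda=\mu/N$. We let $\mu$ vary in a small closed disc in the right half-plane whose centre is its only point in $\Sigma$. All limits in this part refer to $\ell\to\infty$.

By Part I we can choose $u_*\in(0,1)$ with $H(N)=c/N$. As $|H'|\lesssim H/y$ by (\ref{H}), we have $Nn\sim1$ on compact subsets of $0<\xi<\infty$. Writing $(u,v)=\sqrt n\,(\cos\phi,-\sin\phi)$, we obtain from (\ref{flat})
$$\phi'=1+O\Big(n+\frac1y\Big)\,,\qquad\frac{d\log n}{d\xi}=-\frac{d-1}{\xi}(1-\cos2\phi)-Nn\sin4\phi\,.$$
On compact sets $\phi-N\xi$ and $Nn$ are thus uniformly Lipschitz in $\xi$. An integration by parts removes the oscillating terms, and so
\begin{equation}\label{dens}
Nn\to c\,\xi^{1-d}\quad\mbox{locally uniformly in }0<\xi<\infty\,.
\end{equation}

Substitute $(p_j,q_j)=e^{-(i\iota_j+\Lambda)y}(u_j+i\iota_jv_j,\,u_j-i\iota_jv_j)$ and $X_j=(u_j,v_j)$. Then (\ref{sys}) becomes
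\begin{equation}\label{X}
X_j'=\begin{pmatrix}\kappa_j/y&1\\-1&-\kappa_j/y\end{pmatrix}X_j+\begin{pmatrix}0&-1\\1&0\end{pmatrix}G_j\,,
\end{equation}
$$G_j=i\iota_j\Lambda X_j+n\cos2\phi\,(u_j,-v_j)+n\vartheta\sum_lc_l\,\vartheta\cdot X_l\,,\qquad\vartheta=(\cos\phi,\sin\phi)\,.$$
The dot product is bilinear. We have to find a regular solution for which $X=(X_1,\dots,X_d)$ is bounded.

Note that $\kappa_j(\kappa_j-1)=N^2$ for all $j$. Hence (\ref{X}) with $G_j=0$ is solved by $\cF_j=(U,U'-\kappa_jU/y)$, whenever $U''+(1-N^2/y^2)U=0$. We take $U$ from Proposition \ref{LG} with $k=\sqrt{1-\xi^{-2}}$, for which ${\mathcal V}+|k'|k^{-2}\lesssim N^{-1}k^{-3}$. The additive constant in $\varphi$ is chosen such that $\re U$ is the solution which is $O(y^\kappa)$ at the origin. Uniformly for $\xi\ge\xi_0>1$ we then have
\begin{equation}\label{WKB}
\cF_j=k^{-1/2}e^{i\varphi}\big(1,\ ik-\xi^{-1}\operatorname{sgn}\kappa_j\big)+o(1)\,.
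\end{equation}
For $y\ge N+N^{1/3}$ we have $|U|\lesssim k^{-1/2}$ and $|U'|\lesssim k^{1/2}$. Gronwall's inequality in the variable $N^{-1/3}y$ extends this to
\begin{equation}\label{turn}
|U|\lesssim N^{1/6}\,,\quad|U'|\lesssim N^{-1/6}\qquad\mbox{for }|y-N|\le N^{1/3}\,.
\end{equation}
Since $\det(\cF_j,\bar\cF_j)=-2i$, the substitution $X_j=C_j\cF_j+D_j\bar\cF_j$ turns (\ref{X}) into
\begin{equation}\label{CD}
C_j'=-\tfrac i2\,\bar\cF_j\cdot G_j\,,\qquad D_j'=\tfrac i2\,\cF_j\cdot G_j\,.
\end{equation}
We treat three ranges of $y$ separately.

\smallskip\noindent
{\bf Range 1:} $y\le y_1:=N-N^{1/3}$.\\
Here $|\Lambda|+n\le o(1)\,\frac{N-y}{y}$. This follows from $n<1$ where $\xi$ is small, and from (\ref{dens}) elsewhere. As $|\kappa_j|\ge N-1$, system (\ref{X}) implies
$$\frac12\Big(\sum_j\operatorname{sgn}\kappa_j\,(|u_j|^2-|v_j|^2)\Big)'\ge\Big(\frac{N-1}{y}-1-O(|\Lambda|+n)\Big)|X|^2\ge\frac{N-y}{2y}|X|^2\,.$$
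At $y_1$ we have $|\kappa_j|/y_1=1+O(N^{-2/3})$. By (\ref{turn}) the sum on the left is therefore $O(|C|^2+|D|^2)$ at this point. For a regular solution we conclude
$$\int_0^{y_1}\frac{N-y}{y}|X|^2dy\lesssim|C(y_1)|^2+|D(y_1)|^2\,.$$
The same argument gives $\int_0^{y_1}\frac{N-y}{y}|\re\cF_j|^2dy\lesssim1$. Now $D_j-C_j=i\det(\re\cF_j,X_j)$ vanishes at $y=0$ and has the derivative $i\re\cF_j\cdot G_j$. By the Cauchy-Schwarz inequality
\begin{equation}\label{refl}
|D(y_1)-C(y_1)|\le o(1)\,|C(y_1)|\,.
\end{equation}
In particular $C(y_1)\in\C^d$ parametrizes the regular solutions, holomorphically in $\mu$.

\smallskip\noindent
{\bf Range 2:} $y_1/N\le\xi\le R$, with $R$ fixed.\\
In the variable $\xi$ the coefficients of (\ref{CD}) are $O(1+|\xi-1|^{-1/2})$, which is integrable. For $\xi>1$ we have $0<k<1$. Hence all terms with one of the factors $e^{\pm2i\phi}$, $e^{\pm2i\varphi}$, $e^{\pm2i\phi\pm2i\varphi}$ tend weakly to zero, again by integration by parts. In particular the matrix $\vartheta\otimes\vartheta$ can be replaced by $I/2$. Put $\tau=\sqrt{\xi^2-1}$, so that $d\tau=d\xi/k$. By (\ref{WKB})
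$$\tfrac k2|\cF_j|^2\to1\,,\qquad\tfrac k2\,\bar\cF_2\cdot\cF_1\to k(k+i/\xi)=\Theta(\tau)\,.$$
Together with (\ref{dens}) and $c_3\to0$ this shows that the coefficients of the equations for $C$ converge weakly to those of
\begin{equation}\label{limit}
\begin{aligned}
\dot C_1&=\mu C_1-\tfrac{ic}{2}(1+\tau^2)^{-s_d}(C_1+\bar\Theta C_2)\,,\\
\dot C_2&=-\mu C_2-\tfrac{ic}{2}(1+\tau^2)^{-s_d}(\Theta C_1+C_2)\,,\\
\dot C_3&=-\mu C_3-\tfrac{ic}{2}(1+\tau^2)^{-s_d}(C_1+\bar\Theta C_2)\qquad(\mbox{if }d=3)\,.
\end{aligned}
\end{equation}
Because $\Theta(-\tau)=\bar\Theta(\tau)$, the limit equations for $D$ say that $C(-\tau):=D(\tau)$ solves (\ref{limit}) on the negative half-line. By the Gronwall and Arzel\`a-Ascoli theorems, the regular solutions with prescribed $C(y_1)$ converge at $\xi=R$ to solutions of the limit equations. By (\ref{refl}) these satisfy $C=D$ at $\tau=0$, so they are solutions of (\ref{limit}) on all of $\R$.

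After removing a common factor of modulus one, the first two equations in (\ref{limit}) are (\ref{ZS}). For bounded $C_1,C_2$ the third has exactly one bounded solution. Hence (\ref{limit}) has a nontrivial bounded solution exactly when $\mu\in\Sigma$.

\smallskip\noindent
{\bf Range 3:} $\xi\ge R$.\\
Since $H$ decreases, $Nn\le2cR^{1-d}+o(1)$. By (\ref{WKB}) we have $\big||\cF_j|^2-2\big|+|\cF_j\cdot\cF_j|\lesssim R^{-1}+o(1)$. So (\ref{CD}) differs from
$$dC_j/d\xi=\iota_j\mu C_j\,,\qquad dD_j/d\xi=-\iota_j\mu D_j$$
by a coefficient matrix of size $O(R^{-1})+o(1)$. We fix $R$ so large that Proposition \ref{dich} applies. The weak convergence found in Range 2 holds on every bounded interval. Hence the matrices ${\mathcal M}$ converge to that of the limit system.

\smallskip
In the notation of Proposition \ref{dich}, consider the determinant of the linear map which sends $C(y_1)$ to the vector $Y_2(R)-{\mathcal M}Y_1(R)$ of the corresponding regular solution. It is holomorphic in $\mu$, and it vanishes exactly when $\mu/N$ is an eigenvalue. We have shown that it converges boundedly to a holomorphic function whose only zero is the centre of the disc. By Hurwitz's theorem there is an isolated eigenvalue $\Lambda_0$ for every large $\ell$.

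\smallskip\noindent
{\bf Part V: Small $\varepsilon>0$.} For $\varepsilon=0$ the quantity $\eta$ of Part I, taken with the starting point $N$, satisfies $\eta(N)\le(1+4c)/N$. We fix $\ell$, and with it $u_*$, so large that (\ref{apriori}) applies and $\Lambda_0$ exists. By continuous dependence (\ref{apriori}) also applies for small $\varepsilon>0$. Thus the interior profile exists on $[0,\infty)$, is bounded uniformly in $\varepsilon$, and converges locally uniformly as $\varepsilon\to0$. The second equation in (\ref{prof}) gives $Q=Q_\infty+O(|z|)$, and $(2\varepsilon)^{d-1}|Q_\infty|^2\le1$ for small $\varepsilon$.

Outside the cone we solve (\ref{prof}) with $P(0)=0$ and $|Q(0)|\le2|Q_\infty|$. Here $\eta(0)=O(\varepsilon)$. By (\ref{apriori}) the solution is global and bounded, and $Q(\infty)$ is a continuous function of $Q(0)$ with $|Q(\infty)|\ge|Q(0)|/2$. The intermediate value theorem and the invariance under constant phases give a value $Q(0)$ with $Q(\infty)=Q_\infty$. The two profiles then define a weak solution $\Psi$ with (a) and (b). All $y$-derivatives of $P,Q$ are bounded near $y=\infty$ by (\ref{prof}), so $\Psi\in\rho^{-\frac12+i\omega}\cP$.

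Finally let $\Lambda$ be close to $\Lambda_0$. For $y\ge R$ and $\varepsilon\le1/(2R)$ we have $\sigma\ge R/2$. The system for $e^{\Lambda y}(p_j,q_j)$ then has the diagonal part $(-\Lambda-2i\iota_j,\Lambda)$, and its other coefficients are $O(R^{-1})$. Proposition \ref{dich} applies for large $R$, and we form the determinant as in Part IV with the basis of Part II. As $\varepsilon\to0$ it converges boundedly to a function with an isolated zero at $\Lambda_0$. So for small $\varepsilon$ there is an eigenvalue $\Lambda$ with $\re\Lambda\ge\frac12\re\Lambda_0$.

The corresponding solution (\ref{mode}) has bounded $y$-derivatives near $y=\infty$, and $q$ tends to zero there. Extended by zero to $r>t$, it defines a nonzero solution $W\in\cA_\gamma$ of $\cL W=0$ with $\gamma=\omega\re\Lambda-\frac12$. For small $\varepsilon$ we have $\gamma\ge\frac12$.
\end{proof}

From now on $\omega$, $\Psi$, $W$ and $\gamma$ are fixed. By (b) the real-linear symmetric map
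$$Sp=2p-(2\varepsilon)^{d-1}\re\langle p,Q_\infty e\rangle\,Q_\infty e$$
on $E$ satisfies $1\le S\le2$. The equation $p'=-iSp$ preserves the norm $|p|_S=(\re\langle Sp,p\rangle)^{1/2}$.

\begin{lemma}\label{L2}
Let $\gamma'>-3/2$ and $f\in\cA_{\gamma'}$. Then there is $w\in\cA_{\gamma'+1}$ with $\cL w=f$ for $t>0$ and $w=0$ for $t=0$.
\end{lemma}
\begin{proof}
The real-linear operator $\cL_0=\rho^{\frac32-i\omega}\cL\rho^{-\frac12+i\omega}$ commutes with dilations. We regard the spinor space as a real vector space and complexify it. The original multiplication by $i$ then becomes a skew-adjoint matrix ${\bf i}$. Taking real parts, it suffices to solve $\cL_0w=\rho^\lambda(\log\rho)^l\Phi$ for $\re\lambda>0$ and $\Phi$ in the complexification of $\cP$.

We construct profiles $\Phi_\lambda$ in this space which vanish at $t=0$, depend meromorphically on $\lambda$, and satisfy $\cL_0(\rho^\lambda\Phi_\lambda)=\rho^\lambda\Phi$. The required solution is then
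$$w=l!\,\operatorname*{Res}_{\lambda'=\lambda}\,(\lambda'-\lambda)^{-l-1}\rho^{\lambda'}\Phi_{\lambda'}\,.$$
It is enough to let $\lambda$ vary in a large disc whose closure lies in the right half-plane.

The $E$-valued polynomials of bounded degree on the sphere form a finite-dimensional space, which is preserved by $K$ and by all other terms of (\ref{lin}). So we have to solve the ordinary differential system (\ref{lin}), with $\partial_\theta$ replaced by $\varepsilon\lambda$ and with a source term. Near the cone it has the form
$$p'=-(2\varepsilon\lambda+2\varepsilon\delta+{\bf i}S)p+O(|z||p|+|q|+1)\,,\qquad q'=O\big(|z|(|p|+|q|+1)\big)\,.$$
We estimate $|p|_S$ and use that $\re\lambda>0$ and that $|z|$ is integrable in $y$. This shows that every solution is bounded near $y=\infty$, together with all its derivatives, and that $q(\infty)$ exists. The bounds are uniform in $\lambda$.

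Outside the cone we take the solution which vanishes at $y=0$. Inside, Proposition \ref{dich} in the variable $-\log y$ shows that the regular solutions form an affine space, parametrized holomorphically in $\lambda$. Its dimension is that of the space in which $q$ takes its values. The requirement that $q(\infty)$ be the same on both sides is therefore a square linear system with holomorphic coefficients.

It remains to see that its determinant does not vanish identically. At a zero $\lambda$ we obtain a nontrivial solution of the complexified equation $\cL w=0$ which is supported in $r\le t$ and satisfies $\|w(t)\|_{L^2}=t^{s_d+\re\lambda}\|w(1)\|_{L^2}$. Since $|F_0'(\Psi)|\le C/t$, the $L^2$ estimate gives $s_d+\re\lambda\le C$. So there is no zero with large real part.
\end{proof}

Let $h=2t+r$. For a large integer $m$ and functions $w$ on $\R^{1+d}$ which vanish for $t<0$, put
$$\|w\|_{2,k}=\big\|h^{-m-\frac{d+1}2}|Z^{\le k}w|\big\|_{L^2_{tx}}\,,\qquad\|w\|_{\infty,k}=\big\|h^{-m}|Z^{\le k}w|\big\|_{L^\infty_{tx}}\,.$$
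The derivatives are taken in the sense of distributions. Let $\Pi=\frac12\chi_0(4z)(I+\alpha_r)$.

\begin{lemma}\label{L3}
Let $k\ge4$ and $B\ge1$. For every $m\ge m_0(k,B,M)$ there is $\epsilon_0>0$ with the following property. Let $\chi$ be a scalar function supported in $\rho\le B$, and suppose that
$$|Z^{\le2k}\chi|\le B\,,\qquad|Z^{\le2k}\psi_{ap}|\le B\rho^{-1/2}\qquad\mbox{on }\operatorname{supp}\chi\cap\{t>0\}\,.$$
Put $\cE=\chi(\cD\psi_{ap}-F(\psi_{ap}))$ for $t>0$ and $\cE=0$ for $t<0$. If
$$\epsilon:=\|\rho\cE\|_{2,2k}+\|\rho\Pi\cE\|_{\infty,k}\le\epsilon_0\,,$$
then the equation
\begin{equation}\label{pert}
\cD w=\chi\big(F(\psi_{ap}+w)-F(\psi_{ap})\big)-\cE
\end{equation}
has a solution which vanishes for $t\le0$ and satisfies $\|w\|_{2,2k}+\|w\|_{\infty,k}\lesssim_m\epsilon$. In particular $\psi_{ap}+w$ solves (\ref{eq}) where $t>0$ and $\chi=1$.
\end{lemma}
\begin{proof}
For $f$ with compact support in $t\ge0$, let $w=\cG f$ be the solution of $\cD w=f$ which vanishes for $t<0$. We first prove
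\begin{align}
\|\cG f\|_{2,j}&\le Cm^{-1}\|\rho f\|_{2,j}\qquad(j\le2k)\,,\label{G2}\\
\|\cG f\|_{\infty,k}&\le C_m\|\rho f\|_{2,k+4}+Cm^{-1}\|\rho\Pi f\|_{\infty,k}\,,\label{Ginf}
\end{align}
where $C$ does not depend on $m$.

Since $\cD h=2+\alpha_r\ge1$, the energy identity with the weight $h^{-2m-d}$ gives (\ref{G2}) for $j=0$. To justify it one adds a positive constant to $h$ and lets it tend to zero. For each $Z$ there are constant matrices $A_Z,B_Z$ with $\cD(Z+A_Z)=(Z+B_Z)\cD$. Hence $(Z+A_Z)\cG=\cG(Z+B_Z)$, and (\ref{G2}) follows for all $j$.

For (\ref{Ginf}) we rescale the sets $\rho\sim2^j$ to unit size. Where $|z|\ge1/8$ the estimate follows from (\ref{G2}), (\ref{KS}) and Sobolev's embedding. Where $|z|\le1/4$ we use
$$2\partial_aw_+=Kw_-/r+f_+\,,\qquad2\partial_bw_-=-Kw_+/r+f_-\,,$$
and the equations obtained from these by applying $a\partial_a$, $b\partial_b$, $\Omega_{ij}$. The second equation and (\ref{G2}) control $k+3$ such derivatives of $w_-$ in $H^1$ with respect to $b$ and in $L^2$ with respect to the other $d\le3$ variables. Hence $k+1$ derivatives of $w_-$ are controlled in $L^\infty$. We now integrate the first equation in $a$, starting from $a=4|b|$. As $\int^ar^{s_d}h^{m-1}da\le m^{-1}r^{s_d}h^m$, this yields (\ref{Ginf}).

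Define $\|w\|=\|w\|_{2,2k}+(mC_m)^{-1}\|w\|_{\infty,k}$. Then $\|\cG f\|\le Cm^{-1}\|\rho f\|$ and $\|\cG\cE\|\lesssim_m\epsilon$. When at most $2k$ derivatives fall on a product, only one factor can receive more than $k$ of them. Therefore the map
$$w\mapsto\rho\chi\big(F(\psi_{ap}+w)-F(\psi_{ap})\big)$$
is the sum of a linear map, whose norm is bounded independently of $m$, and of bounded quadratic and cubic maps. For large $m$ and small $\epsilon_0$ the integral form of (\ref{pert}) is a contraction on a small ball.
\end{proof}

\begin{proof}[{\bf Proof of Prop. \ref{P}}]
By Lemma \ref{L2} we can fix a real-linear right inverse $\cL^{-1}$ on $\cA_{\ge-1/2}$ which raises the order by one and produces functions vanishing at $t=0$. Let
$$\cN(w)=F(\Psi+w)-F_0(\Psi)-F_0'(\Psi)w\,.$$
This consists of $iM\beta(\Psi+w)$ and of terms which are quadratic or cubic in $w$. Thus $\cN$ maps $\cA_{\ge1/2}$ into $\cA_{\ge-1/2}$. If two elements of $\cA_{\ge1/2}$ differ by an element of $\cA_{\ge\gamma'}$, so do their images. Define
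$$w_0^\zeta=0\,,\qquad w_{j+1}^\zeta=\zeta W+\cL^{-1}\cN(w_j^\zeta)\,.$$
These functions are polynomials in $\zeta$ and vanish at $t=0$. By induction
\begin{equation}\label{orders}
w_{j+1}^\zeta-w_j^\zeta\in\cA_{\ge j+\frac12}\,,\qquad w_{j+1}^\zeta-w_{j+1}^{\zeta'}-(\zeta-\zeta')W\in\cA_{\ge\gamma+1}\,.
\end{equation}

Let $k=8$. Choose $B$ such that the bounds in Lemma \ref{L3} hold with $B/2$ for $\Psi$ and for all $\chi=\chi_0(\rho/\rho_0)$, $\rho_0\le1$. Fix $m\ge\max(m_0,\gamma+1)$. The error $\cD\psi_{ap}-F(\psi_{ap})$ of $\psi_{ap}=\Psi+w_{m+1}^\zeta$ equals $\cN(w_m^\zeta)-\cN(w_{m+1}^\zeta)$. It is $O(\rho^m)$ for $\rho\le2$, and so are all its $Z$-derivatives.

Next we make the error flat at $t=0$. If the current error $\cE_j$ vanishes there to order $j$, we subtract
$$\chi_0(4t/r)\,\frac{t^{j+1}}{(j+1)!}\,\partial_t^j\cE_j(0,x)$$
from $\psi_{ap}$. This term and its $Z$-derivatives are $O(\rho^{m+1})$, and it does not change the datum. The new error obeys the same bounds and vanishes to order $j+1$. After $2k$ such steps Lemma \ref{L3} applies for small $\rho_0$, with $\epsilon\lesssim\rho_0$.

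We obtain solutions $\psi^\zeta=\psi_{ap}+w$ in $\rho<\rho_0$ which have the datum (\ref{datum}) and satisfy (i). By (\ref{orders})
$$\psi^\zeta-\psi^{\zeta'}=(\zeta-\zeta')W+O(\rho^{\gamma+\frac12})\,.$$
A nonzero element of $\cA_\gamma$ is not $O(\rho^{\gamma+\frac12})$, so (ii) holds.

It remains to prove (iii), for which we may decrease $\rho_0$. Let $d=3$ and $\psi=\psi^\zeta$. By (i) and (\ref{KS}) only the region $|z|\le1/4$ has to be considered. There (\ref{null}) shows that $\psi_-$ and $K\psi_-$ are Lipschitz in $b$ with constant $O(a^{-1/2})$. Since $\psi-\Psi$ is bounded, we also have
$$\psi_-=\varepsilon^\delta a^{\delta+i\omega}\big(Q_\infty e+O(|b|/a+a^{1/2})\big)\,.$$
Let $0<|b'|\le|b|$, and put $\Delta=a^{-i\omega}(\psi_+(a,b)-\psi_+(a,b'))$ for $a\ge4|b|$. The first equation in (\ref{null}) gives
$$2\varepsilon a\,\partial_a\Delta=-iS\Delta+O\big((|b|/a+a^{1/2})|\Delta|\big)+O(|b-b'|a^{-1/2})\,.$$
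At $a=4|b|$ we have $|\Delta|\lesssim|b-b'||b|^{-1/2}$ by (i). Gronwall's inequality for $|\Delta|_S$ propagates this bound to larger $a$. The choice $b'=-b\to0$ shows that $\psi_+$ has no jump, and the limit $b'\to b$ gives $|\partial_b\psi_+|\lesssim|b|^{-1/2}$. This proves (iii).
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{T2}}]
The solution $\psi=\psi^\zeta$ was constructed on $[0,3T]$. Fix $0<t_1\le T/2$. It suffices to approximate $\psi$ on $[2t_1,2T]$. We can then shift the time by $2t_1$, let $t_1\to0$ and take a diagonal sequence.

Let $\psi_\eta$ be the convolution of $\psi$ with a space-time mollifier at scale $\eta$. Take $\chi=\chi_1(t)\chi_0(r/R)$, where $\chi_1\in C_0^\infty(t_1,3T)$ equals $1$ on $[2t_1,2T]$ and $R$ is large. We want to apply Lemma \ref{L3} with $k=4$ and $\psi_{ap}=\psi_\eta$, so that
$$\cE=\chi\big(F(\psi)_\eta-F(\psi_\eta)\big)\,.$$
The fields $Z$ have linear coefficients. Hence the commutator of $Z$ with the mollification is a mollification at the same scale whose kernel has mean zero. It follows that $|Z^{\le8}\psi_\eta|$ and $|Z^{\le8}\cE|$ are uniformly bounded on the support of $\chi$, and that $\|\rho\cE\|_{2,8}\to0$ as $\eta\to0$.

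Next we show that $\Pi\cE\to0$ uniformly. By (\ref{null}) the function $(I-\alpha_r)\psi$ is Lipschitz across the cone. Since $\beta$ anticommutes with $\alpha_r$, the expression $(I+\alpha_r)F(\psi)$ is a real-affine function of $(I+\alpha_r)\psi$ when $(I-\alpha_r)\psi$ is held fixed. On a ball of radius $\eta$ both $\alpha_r$ and $(I-\alpha_r)\psi$ are constant up to $O(\eta)$, and affine maps commute with averages. Thus $\Pi\cE=O(\eta)$. Repeated use of $\|Zf\|_{L^\infty}^2\lesssim\|f\|_{L^\infty}\|Z^2f\|_{L^\infty}$ now gives $\|\rho\Pi\cE\|_{\infty,4}\to0$.

Lemma \ref{L3} provides solutions $w_\eta$ of (\ref{pert}) which tend to zero in $L^\infty$ on $[0,2T]\times\R^d$. If $R$ is large, they are supported in $r<R$ there, by finite propagation speed. They are bounded solutions of a symmetric hyperbolic system with smooth coefficients and zero data, and are therefore smooth. So $\psi_\eta+w_\eta$ is a smooth, compactly supported solution of (\ref{eq}) on $[2t_1,2T]$.

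For $0\le s<s_d$ the functions $\psi_\eta$ and $\cE$ are uniformly bounded in $L^\infty\cap H^s$ on $[t_1,2T]$. Gronwall's inequality then bounds $w_\eta$ in $H^s$. Interpolation with $L^2$ shows that $w_\eta\to0$ in $C^0([2t_1,2T],H^s)$ for all $s<s_d$. Since $\psi_\eta\to\psi$ in the same spaces, the proof is finished.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{C1}}]
We may assume $s\ge0$ in the statement about density. Since $s<d/2$, the space $C_0^\infty(\R^d\setminus\{0\})$ is dense in $H^s$. By scaling $\|\chi_0(r/r_0)\Psi(0)\|_{H^s}\lesssim r_0^{s_d-s}$ for $r_0\le1$. Hence the data of Theorem \ref{T1} are dense.

The charge is continuous on $L^2$, and for $d=3$ the energy is continuous on $H^{3/4}$. By Theorem \ref{T2} they are therefore conserved by $\psi^\zeta$. Finally, Theorem \ref{T2} for two values of $\zeta$ gives two sequences of smooth data which converge to $\psi_0$ in $H^s$, while the corresponding solutions have different limits on every interval $(0,T')$, $T'\le T$.
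\end{proof}

\end{document}
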